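# Positive Ricci curvature does not imply bi-Lipschitz embeddability

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge 6$ we construct a complete metric of positive Ricci curvature on $\mathbb R^n$ that admits no bi-Lipschitz embedding into Hilbert space. This gives a negative answer to the Euclidean embedding problem for manifolds of nonnegative Ricci curvature. We also construct compact Ricci limit spaces with no such embedding and, for $n\ge15$, complete metrics of positive Ricci curvature that do not embed into $L^1$.

## 1. Introduction

For a metric space $Z$ and a Banach space $E$, let $c_E(Z)$ be the infimum of those $D$ for which some $\Phi:Z\to E$ satisfies
$$D^{-1}d(P,P')\le\|\Phi(P)-\Phi(P')\|\le d(P,P')\qquad\text{for all }P,P'\in Z.$$
The following problem is stated by Zolotov [Z, Question 13].

> **Question.** Given $n$, are there $N(n)$ and $D(n)$ such that every complete $n$-dimensional Riemannian manifold with $\mathrm{Ric}\ge0$ embeds into $\mathbb R^{N(n)}$ with distortion less than $D(n)$?

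### Previous results

- These manifolds are doubling, so their snowflakes embed by Assouad's theorem [A]. Doubling alone does not give a bi-Lipschitz embedding, as the Heisenberg group (Pansu, Semmes) and Laakso's examples [L] show.
- Eriksson-Bique [E] obtained uniform embeddings for sets of bounded diameter in manifolds with $|\sec|\le1$. He conjectured the same under a lower Ricci bound and a lower volume bound [E, Conjecture 1.11].
- Zolotov [Z] answered the Question affirmatively for nonnegative *sectional* curvature, even for Alexandrov spaces. He also embedded balls uniformly under any lower sectional curvature bound. Neither result needs a volume bound.
- Colding and Naber [CN] embedded bounded subsets of the Reifenberg sets of noncollapsed Ricci limit spaces.

To my knowledge, no manifold with $\mathrm{Ric}\ge0$ and no compact finite-dimensional RCD space was known that fails to embed into a Euclidean space.

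### New results

A Banach space is *$q$-uniformly convex*, where $q\ge2$, if for some $K$ and all $v,w$,
$$\Big\|\frac{v+w}2\Big\|^q+K^{-q}\Big\|\frac{v-w}2\Big\|^q\le\frac{\|v\|^q+\|w\|^q}{2}.\tag{1}$$
Hilbert space is $2$-uniformly convex and $L^q$ is $q$-uniformly convex. Set
$$p_6=8/3,\qquad p_n=\min\{4,\,1+\sqrt{n-3}\}\quad(n\ge7).$$

**Theorem A.** *Let $n\ge6$ and $2<p<p_n$. There is a complete smooth metric on $\mathbb R^n$ with $\mathrm{Ric}>0$ such that, for every $q$-uniformly convex space $E$ with $2\le q<p$, some $c>0$ and all large $R$,*
$$c_E(B(0,R))\ge c(\log R)^{1/q-1/p}.$$
*In particular, this manifold has no bi-Lipschitz embedding into Hilbert space.*

**Theorem B.** *Let $n\ge6$ and $2<p<p_n$. There is a sequence of metrics on $S^{n-3}\times\mathbb T^3$, with $\mathrm{Ric}\ge-(n-1)$ and bounded diameter, whose Gromov–Hausdorff limit has no bi-Lipschitz embedding into any $q$-uniformly convex space with $2\le q<p$.*

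With a limit measure, this limit is a compact $\mathrm{RCD}(-(n-1),n)$ space.

**Theorem C.** *Let $n\ge15$ and $2<p<4$. There is a complete smooth metric on $\mathbb R^n$ with $\mathrm{Ric}>0$ such that $c_{L^1}(B(0,R))\ge c(\log R)^{1/2-1/p}$ for some $c>0$ and all large $R$.*

Thus the answer to the Question is negative for every $n\ge6$, even if $N$ and $D$ may depend on the manifold. Rescaling the metric in Theorem A shows that the volume hypothesis in Eriksson-Bique's conjecture cannot be dropped. We do not settle that noncollapsed conjecture, or the Question for $n=3,4,5$.

### The idea

Rizzi [R] showed that the Grushin half-plane satisfies a better synthetic curvature bound than the whole plane, because its geodesics do not cross the singular line. With a weight vanishing on the boundary, the half-plane is even a Ricci limit space (Pan–Wei [PW]; see also [RS]). So the boundary of a half-space can carry sub-Riemannian behaviour while the space keeps a lower Ricci bound.

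The Grushin plane itself embeds in a Euclidean space [S]. We take the product of a Grushin half-plane with $\mathbb R^2$ and twist its boundary line over $\mathbb R^2$, with strength $\varepsilon_j$ at the $j$-th scale. Suppose this line has Hausdorff dimension $1+\beta$. Keeping the Ricci curvature positive costs $\sum\varepsilon_j^2$, whereas the obstruction to embedding in Hilbert space is $\sum\varepsilon_j^{2/(1+\beta)}$. We make the first sum converge and the second diverge.

The warping functions below modify those of Wei [W] and Pan–Wei. The obstruction is modelled on the vertical-versus-horizontal inequality of Lafforgue and Naor [LN] for the Heisenberg group. To reach dimension six we replace that group by a connection built from a Weierstrass function, and we prove the inequality for it directly.

## 2. Twisted metrics of positive Ricci curvature

Fix integers $k,m\ge2$ and numbers $0<\beta\le1$, $0<b<1$ and $\frac12<\sigma<1$ such that
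$$kb>1+\beta,\qquad kb(1-b)>\beta(1+\beta).\tag{2}$$
Put
$$\alpha=\frac1{1+\beta},\qquad p=\frac{1+\beta}{\sigma},\qquad \psi(t)=t^\alpha(1+|\log t|)^{-1/p}.$$

Let $0<\rho\le1$. On $\mathbb R^{k+1}\times\mathbb R^m\times\mathbb R$, let $r$ be the norm on the first factor and let $x,z$ be the remaining coordinates. Write $s=\rho^2+r^2$.

Let $\omega=\sum_i\omega_i(r,x)\,dx_i$ be smooth and independent of $r$ for $r\le\rho$. With $\partial^l$ denoting any partial derivative of order $l$ in $(r,x)$, assume that
$$|\partial^l\omega_i|\le C_0s^{(\beta-l)/2}\quad(l=1,2),\qquad|\omega_i(r,x)-\omega_i(0,x')|\le C_0(r+|x-x'|)^\beta.\tag{3}$$
Positive constants $c,C$ may depend on the fixed parameters and on $C_0$, but never on $\rho$.

For large $\Lambda$ and small $\delta>0$, let $\varepsilon(\tau)=(1+\tau^2/\Lambda^2)^{-\sigma/2}$ and
$$f=\rho^{1-b}\,r\,s^{(b-1)/2},\qquad a=\exp\Big(\delta\int_{\log s}^\infty\varepsilon(\tau)^2d\tau\Big),\qquad h=\delta\, s^{-\beta/2}\varepsilon(\log s).$$
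Since $2\sigma>1$, the function $\varepsilon^2$ is integrable on $\mathbb R$. Define
$$g=dr^2+f^2g_{S^k}+a^2|dx|^2+h^2(dz+\omega)^2.\tag{4}$$

**Proposition 1.** *One can choose $\Lambda$ and $\delta$ independently of $\rho$ so that $g$ is smooth and complete, $\mathrm{Ric}_g>0$, $1\le a\le2$, and $h$ is decreasing in $r$.*

*Proof.* The functions $f/r$, $a$ and $h$ are smooth in $r^2$, and $f'(0)=1$. So $g$ is smooth. Along a curve of finite length, $r$ and $x$ are bounded because $a\ge1$. Then $1/h$ and $\omega$ are bounded, and so is $z$. Hence $g$ is complete.

*Step 1: the untwisted metric.* Let $g_0$ be (4) with $\omega=0$. Its Ricci tensor is diagonal, with eigenvalues
$$\begin{aligned}
\mathrm{Ric}_r&=-k\frac{f''}f-m\frac{a''}a-\frac{h''}h,\\
\mathrm{Ric}_S&=-\frac{f''}f+(k-1)\frac{1-f'^2}{f^2}-\frac{f'}f\Big(m\frac{a'}a+\frac{h'}h\Big),\\
\mathrm{Ric}_w&=-\Big(\frac{w'}w\Big)'-\frac{w'}w\Big(k\frac{f'}f+m\frac{a'}a+\frac{h'}h\Big).
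\end{aligned}\tag{5}$$
Here $w=a$ for the $x$-directions and $w=h$ for the $z$-direction. Differentiation gives
$$0<f'\le1,\qquad\frac{f'}f=\frac{\rho^2+br^2}{rs},\qquad-\frac{f''}f=\frac{(1-b)(3\rho^2+br^2)}{s^2}.$$

Let a dot denote $d/d\tau$, and evaluate functions of $\tau$ at $\log s$. Then $w'/w=-\gamma_w r/s$, where
$$\gamma_a=2\delta\varepsilon^2,\qquad\gamma_h=\beta-2\dot\varepsilon/\varepsilon.$$
The function $\dot\varepsilon/\varepsilon=-\sigma\tau/(\Lambda^2+\tau^2)$ and its derivative are $O(1/\Lambda)$. So for large $\Lambda$ we have $\gamma_h\ge\beta/2$ and $|\dot\gamma_w|\le C\gamma_w/\Lambda$. In particular $a',h'\le0$. Also
$$-\Big(\frac{w'}w\Big)'=\frac{\gamma_w(\rho^2-r^2)+2\dot\gamma_wr^2}{s^2}.$$
With $\eta=\delta+1/\Lambda$, substitution in (5) yields
$$\begin{aligned}
s^2\,\mathrm{Ric}_r&=\big(3k(1-b)+\beta+O(\eta)\big)\rho^2+\big(kb(1-b)-\beta(1+\beta)+O(\eta)\big)r^2,\\
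s^2\,\mathrm{Ric}_w&=\gamma_w\Big[(k+1)\rho^2+\big(kb-1-\beta+O(\eta)\big)r^2\Big],\\
\mathrm{Ric}_S&\ge-f''/f\ge b(1-b)/s.
\end{aligned}$$

Fix $\Lambda$ large. By (2) there is $c_0>0$ such that, for all sufficiently small $\delta$, we have $a\le2$ and
$$\mathrm{Ric}_r,\ \mathrm{Ric}_S,\ \mathrm{Ric}_h\ge c_0/s,\qquad \mathrm{Ric}_a\ge c_0\delta\varepsilon^2/s.\tag{6}$$

*Step 2: the twist.* In this step, constants are also independent of $\delta$. Write $g=g_B+h^2(dz+\omega)^2$, $\Omega=d\omega$ and $U=h^{-1}\partial_z$. Identify vectors $V$ on the base with their horizontal lifts. The standard Kaluza–Klein formulas are
$$\begin{aligned}
\mathrm{Ric}(V,V)&=\mathrm{Ric}_B(V,V)-h^{-1}\nabla^2h(V,V)-\tfrac12h^2|\Omega(V,\cdot)|^2,\\
\mathrm{Ric}(U,U)&=-h^{-1}\Delta h+\tfrac14h^2\Omega_{\mu\nu}\Omega^{\mu\nu},\\
|\mathrm{Ric}(U,V)|&=\tfrac12h^{-2}\,|\mathrm{div}_B(h^3\Omega)(V)|.
\end{aligned}$$
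The terms not involving $\Omega$ form the Ricci tensor of $g_0$.

By (3), $h^2|\Omega|^2\le C\delta^2\varepsilon^2/s$. The divergence has no spherical components. Its other components are
$$(f^ka^m)^{-1}\,\partial_\mu\big(f^ka^mh^3\Omega^{\mu\nu}\big),\qquad\mu,\nu\in\{r,x_1,\dots,x_m\}.$$
We have $|a'/a|,|h'/h|\le Cs^{-1/2}$. The factor $f'/f$ multiplies only $\Omega^{r\nu}$, which vanishes for $r\le\rho$. For $r\ge\rho$ we have $f'/f\le1/r\le\sqrt{2/s}$. Thus (3) gives
$$|\mathrm{Ric}(U,V)|\le Chs^{(\beta-2)/2}|V|=C\delta\varepsilon|V|/s.$$
Combining this with (6),
$$\begin{aligned}
s\,\mathrm{Ric}(V+tU,V+tU)&\ge c_0(\delta\varepsilon^2|V|^2+t^2)-C\big(\delta^2\varepsilon^2|V|^2+\delta\varepsilon|V||t|\big)\\
&\ge(c_0-C'\sqrt\delta)\,(\delta\varepsilon^2|V|^2+t^2).
\end{aligned}$$
Fix $\delta<1$ small enough that $C'\sqrt\delta<c_0$. The bound extends to $r=0$ by continuity. ∎

We identify the *axis* $\{r=0\}$ with $\mathbb R^m\times\mathbb R$. Write $T_t$ for translation by $t$ in $z$. A curve in the axis is *horizontal* if $dz+\omega$ vanishes on it. Its length is then at most twice the Euclidean length of its projection to $\mathbb R^m$.

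**Lemma 2.** *For $P$ on the axis and $|t'|\ge t>0$,*
$$d(P,T_tP)\le3t^\alpha,\qquad d(P,T_{t'}P)\ge c\psi(t)-\rho.$$

*Proof.* Go out radially to $r=t^\alpha$, move by $t$ in $z$, and return. Since $h(r)\le r^{-\beta}$, this path has length at most $3t^\alpha$.

Now take a curve of length $\ell$ from $P=(x_0,z_0)$ to $T_{t'}P$. On it, $r\le\ell$ and $|x-x_0|\le\ell$. Its $x$-projection is closed, so
$$t'=\int(dz+\omega)-\int\sum_i\big(\omega_i(r,x)-\omega_i(0,x_0)\big)dx_i.$$
By (3) and the monotonicity of $h$,
$$t\le\ell/h(\ell)+C\ell^{1+\beta}\le C\,\Psi(\rho+\ell),\qquad\text{where }\Psi(L)=L^{1+\beta}(1+|\log L|)^\sigma.$$
Here we used that $\Psi$ is increasing, which holds because $\sigma<1$. For any $c>0$,
$$\Psi(c\psi(t))\le2c^{1+\beta}(1+|\log c|)^\sigma\,t.$$
For small $c$, these inequalities force $\rho+\ell\ge c\psi(t)$. ∎

## 3. A Weierstrass connection

In Sections 3 and 4 we take $m=2$ and $\beta<1$, and write $(x,y)$ for the coordinates on $\mathbb R^2$. Fix an integer $\lambda\ge2$ so large that
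$$\frac2{\lambda^\beta-1}+\frac\pi{\lambda^{1-\beta}-1}\le\frac14.\tag{7}$$
Fix a smooth function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $I\subset\mathbb Z$ put
$$A_I(r,x)=\sum_{i\in I}\lambda^{i\beta}\chi(r/\lambda^i)\sin(x/\lambda^i),\qquad W_I(x)=A_I(0,x).$$
The series converges locally uniformly because $0<\beta<1$.

**Lemma 3.** *The following hold with constants independent of $I$.*

1. *$|A_I(r,x)-W_I(x')|\le C(r+|x-x'|)^\beta$. In particular $|W_I(x)|\le C|x|^\beta$.*
2. *If $\lambda^i\ge\rho$ for all $i\in I$, then $\omega=A_I\,dy$ satisfies the hypotheses of Section 2.*
3. *For every $x\in\mathbb R$ and $i\in I$, there is $\xi\in\{\pi\lambda^i/2,\ \pi\lambda^i\}$ with $|W_I(x+\xi)-W_I(x)|\ge\lambda^{i\beta}/4$.*

*Proof.* (1) With $\ell=r+|x-x'|$, the difference is at most
$$C\sum_{i\in\mathbb Z}\lambda^{i\beta}\min\{1,\ell\lambda^{-i}\}\le C\ell^\beta.$$

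(2) For $r\le\rho$ all the cutoffs equal $1$. Only terms with $\lambda^i\ge\max\{\rho,r/2\}\ge\sqrt{s/5}$ contribute at radius $r$. Their derivatives of order $l\ge1$ are $O(\lambda^{i(\beta-l)})$. Summing gives smoothness and the first part of (3). The second part is (1).

(3) For any $\theta$, one of $|\sin(\theta+\pi)-\sin\theta|$ and $|\sin(\theta+\pi/2)-\sin\theta|$ is at least $1/2$: the first if $|\sin\theta|\ge1/4$, and the second otherwise. So for one choice of $\xi$, the $i$-th term changes by at least $\lambda^{i\beta}/2$. By (7), the other terms change in total by at most
$$\sum_{l<i}2\lambda^{l\beta}+\sum_{l>i}\pi\lambda^i\lambda^{l(\beta-1)}\le\lambda^{i\beta}/4.\qquad∎$$

## 4. The obstruction

Fix $I\subset\mathbb Z$ and write $W=W_I$. On $\mathbb R^3$ consider the horizontal fields
$$X=\partial_x,\qquad Y=\partial_y-W(x)\partial_z.$$
The flow of $Y$ is $(x,y,z)\mapsto(x,y+t,z-tW(x))$. Both flows move points along straight lines, preserve Lebesgue measure and commute with vertical translations. This uses only the continuity of $W$.

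Let $E$ satisfy (1). Constants may now depend on $q$ and $K$. A *test map* is a continuous, compactly supported map $u:\mathbb R^3\to E$ that is uniformly Lipschitz in the flow parameter along the lines of $X$ and $Y$.

Since $E$ is reflexive, Lipschitz curves in $E$ are differentiable almost everywhere and are the integrals of their derivatives. Thus $Xu$ and $Yu$ exist almost everywhere on each line of the corresponding field. Write $\|\cdot\|_q$ for the norm of $L^q(\mathbb R^3;E)$, put $T_tu=u\circ T_t$, and set
$$G(u)=\|Xu\|_q+\|Yu\|_q,\qquad H(u)=\sup_{t>0}t^{-\alpha}\|T_tu-u\|_q.$$
Call an integer $j$ *active* if $\lfloor\log_\lambda2^{j\alpha}\rfloor\in I$.

**Lemma 4.** *If $j$ is active and $u$ is a test map, then $\|T_{2^j}u-u\|_q\le C2^{j\alpha}G(u)$.*

*Proof.* Put $t=2^j$ and take $i\in I$ with $\lambda^i\le t^\alpha<\lambda^{i+1}$. Fix $x$, choose $\xi$ by Lemma 3(3), and set
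$$\theta=\frac t{W(x)-W(x+\xi)}.$$
Then $|\theta|\le4t\lambda^{-i\beta}\le Ct^\alpha$.

Starting at $(x,y,z)$, follow $X$ for time $\xi$, then $Y$ for time $\theta$, then $X$ for time $-\xi$, and then $Y$ for time $-\theta$. The endpoint is $(x,y,z+t)$.

Let $[v]_x$ be the $L^q(\mathbb R^2;E)$ norm of $v(x,\cdot,\cdot)$. The times $\xi$ and $\theta$ do not depend on $(y,z)$, and the flows act on $(y,z)$ by translations. Minkowski's inequality therefore gives
$$[T_tu-u]_x\le2\int_0^{\pi\lambda^i}[Xu]_{x+\tau}\,d\tau+Ct^\alpha\big([Yu]_x+[Yu]_{x+\pi\lambda^i/2}+[Yu]_{x+\pi\lambda^i}\big).$$
Now take the $L^q$ norm in $x$. ∎

Uniform convexity improves this bound at each scale to a bound on the sum over scales.

**Proposition 5.** *If all integers in $[j_0,j_1]$ are active, then every test map satisfies*
$$\Big(\sum_{j=j_0}^{j_1}\big(2^{-j\alpha}\|T_{2^j}u-u\|_q\big)^q\Big)^{1/q}\le C\big(G(u)+H(u)\big),$$
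*with $C$ independent of $I$, $j_0$ and $j_1$.*

*Proof.* Define the commuting operators
$$S_j=T_{2^j},\qquad M_j=2^{-j}\int_0^{2^j}T_t\,dt,\qquad D_j=\partial_zM_j=2^{-j}(S_j-1).$$
Then $M_{j+1}=\frac12(1+S_j)M_j$ and $D_{j+1}=\frac12(1+S_j)D_j$. Each $M_j$ is a contraction of $L^q$, preserves test maps, and commutes with $X$ and $Y$.

*Step 1: horizontal derivatives.* For $v\in L^q$, apply (1) pointwise to $M_jv$ and $S_jM_jv$, and integrate:
$$\|M_{j+1}v\|_q^q+K^{-q}\|(M_j-M_{j+1})v\|_q^q\le\|M_jv\|_q^q.$$
This telescopes in $j$. Put $u_j=(M_j-M_{j+1})u$. Taking $v=Xu$ and $v=Yu$ gives
$$\Big(\sum_jG(u_j)^q\Big)^{1/q}\le KG(u).\tag{8}$$

*Step 2: vertical derivatives.* Put $b_j=2^{j(1-\alpha)}\|\partial_zM_j^2u\|_q$. We have
$$\partial_z(M_j^2-M_{j+1}^2)u=(D_j+D_{j+1})u_j.$$
For active $j$, Lemma 4 bounds the norm of the right side by
$$2\|D_ju_j\|_q\le C2^{-j(1-\alpha)}G(u_j).$$
Also $b_{j_1}\le2^{j_1(1-\alpha)}\|D_{j_1}u\|_q\le H(u)$. Hence, for $j_0\le j\le j_1$,
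$$b_j\le C\sum_{i=j}^{j_1-1}2^{-(i-j)(1-\alpha)}G(u_i)+2^{-(j_1-j)(1-\alpha)}H(u).$$
Since $\alpha<1$, Young's convolution inequality and (8) give
$$\Big(\sum_{j=j_0}^{j_1}b_j^q\Big)^{1/q}\le C\big(G(u)+H(u)\big).\tag{9}$$

*Step 3: removing the averages.* For $t>0$ we have $\|(T_t-1)M_j^2u\|_q\le t\|\partial_zM_j^2u\|_q$. Moreover
$$M_j^2-M_{j+1}^2=\Big(\tfrac12(1-S_j)+\tfrac14(1-S_j^2)\Big)M_j^2.$$
So both $\|(S_j-1)M_j^2u\|_q$ and $\|(M_j^2-M_{j+1}^2)u\|_q$ are at most $2^{j\alpha}b_j$.

The operator $M_{j_0}^2$ is an average of translations by at most $2^{j_0+1}$. Thus $\|u-M_{j_0}^2u\|_q\le2^{(j_0+1)\alpha}H(u)$. It follows that
$$\begin{aligned}
2^{-j\alpha}\|S_ju-u\|_q&\le b_j+2\cdot2^{-j\alpha}\|u-M_j^2u\|_q\\
&\le2\sum_{i=j_0}^j2^{-(j-i)\alpha}b_i+4\cdot2^{-(j-j_0)\alpha}H(u).
\end{aligned}$$
Young's inequality and (9) finish the proof. ∎

For $R\ge1$ let $Q_R=[-R,R]^2\times[-R^{1+\beta},R^{1+\beta}]$.

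**Corollary 6.** *Suppose that all integers in $[j_0,j_1]$ are active and that $2^{j_1}\le R^{1+\beta}/4$. Let $\iota:\mathbb R^3\to Z$ be a continuous map into a metric space such that:*

- *(a) $\iota$ is $2$-Lipschitz in the flow parameter along the lines of $X$ and $Y$;*
- *(b) $d(\iota P,\iota T_tP)\le C_1t^\alpha$ for all $P$ and all $t>0$;*
- *(c) $d(\iota P,\iota T_{2^j}P)\ge c_1\psi(2^j)$ for all $P$ and all $j_0\le j\le j_1$.*

*Then $\iota(Q_R)$ lies within distance $(4+C_1)R$ of $\iota(0)$, and*
$$c_E(\iota(Q_R))\ge c\Big(\sum_{j=j_0}^{j_1}(1+|j|)^{-q/p}\Big)^{1/q},$$
*with $c$ independent of $R$, $j_0$ and $j_1$.*

*Proof.* Since $W(0)=0$, we can reach $(x,y,z)$ from $0$ by following $Y$ for time $y$, then $X$ for time $x$, and then applying $T_z$. This gives the first claim.

Let $\Phi:\iota(Q_R)\to E$ be $1$-Lipschitz with $D$-Lipschitz inverse, and normalize it so that $\Phi(\iota 0)=0$. Then $\|\Phi\|\le CR$. Fix a smooth $\zeta:\mathbb R^3\to[0,1]$ supported in $(-1,1)^3$ and equal to $1$ on $[-\frac12,\frac12]^3$. Put
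$$\zeta_R(x,y,z)=\zeta(x/R,\,y/R,\,z/R^{1+\beta}),\qquad u=\zeta_R\cdot(\Phi\circ\iota),$$
and extend $u$ by zero outside $Q_R$.

Lemma 3(1) gives $|X\zeta_R|,|Y\zeta_R|\le C/R$. Also
$$|T_t\zeta_R-\zeta_R|\le C\min\{1,t/R^{1+\beta}\}\le Ct^\alpha/R.$$
By (a) and (b), $u$ is therefore a test map, and pointwise $\|Xu\|,\|Yu\|\le C$ and $\|T_tu-u\|\le Ct^\alpha$. These functions are supported in sets of measure at most $2|Q_R|$. Hence
$$G(u)+H(u)\le C|Q_R|^{1/q}.$$

On the box $[-R/2,R/2]^2\times[-R^{1+\beta}/4,R^{1+\beta}/4]$ we have $\zeta_R=T_{2^j}\zeta_R=1$ for $j\le j_1$. So (c) gives
$$2^{-j\alpha}\|T_{2^j}u-u\|_q\ge cD^{-1}(1+|j|)^{-1/p}|Q_R|^{1/q}\qquad(j_0\le j\le j_1).$$
Proposition 5 now gives the required lower bound on $D$. ∎

## 5. Proofs of the theorems

### Parameters for Theorems A and B

Put $m=2$ and $k=n-4$. Choose $\beta$ with $p<2(1+\beta)<p_n$, and set $\sigma=(1+\beta)/p$. Then $0<\beta<1$ and $\frac12<\sigma<1$. We check that (2) can be satisfied.

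If $n=6$, then $k=2$ and $\beta<1/3$. At $b=(1+\beta)/2$ we have
$$2b(1-b)=(1+\beta)(1-\beta)/2>\beta(1+\beta).$$
So any slightly larger $b$ satisfies (2).

If $n\ge7$, take $b=1/2$. The inequality $1+2\beta<\sqrt{k+1}$ is equivalent to $\beta(1+\beta)<k/4$. Also $1+\beta<k/2$, because $\beta<1/2$ when $k=3$ and $\beta<1$ when $k\ge4$.

### Proof of Theorem A

Take $\rho=1$, $I=\{i\ge0\}$ and $\omega=A_I\,dy$. By Lemma 3 and Proposition 1, (4) is a complete metric on $\mathbb R^n$ with $\mathrm{Ric}>0$.

Let $\iota$ be the inclusion of the axis. Every $j\ge0$ is active. Condition (a) of Corollary 6 holds because $a\le2$. Lemma 2 gives (b) with $C_1=3$, and it gives (c) for all $j$ at least some fixed $j_0\ge0$.

Take $j_1=\lfloor\log_2(R^{1+\beta}/4)\rfloor$. For $q<p$ and large $R$, Corollary 6 gives
$$c_E(B(0,8R))\ge c(\log R)^{1/q-1/p}.\qquad∎$$

### Proof of Theorem B

For $N\ge1$ take $\rho_N=\lambda^{-N}$, $I_N=\{-N,\dots,0\}$ and $\omega=A_{I_N}dy$. Since $\lambda$ is an integer, the metric (4) descends to $\mathbb R^{k+1}\times\mathbb T^3$, where $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$. Note that $\omega=0$ for $r\ge2$.

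*Closing up the manifolds.* Fix a smooth nondecreasing $\vartheta:[0,3]\to[0,3]$ that is the identity on $[0,2]$ and constant near $3$. On $\{r\le3\}$, replace $f,a,h$ by their compositions with $\vartheta$. Double the result along $\{r=3\}$. This gives a smooth closed Riemannian manifold $Z_N$ diffeomorphic to $S^{n-3}\times\mathbb T^3$.

On $[2,3]$, each new warping function $w$ satisfies $|w'/w|+|w''/w|\le C$ uniformly in $N$. By (5) and the inequality $(1-f'^2)/f^2\ge-(f'/f)^2$, we get $\mathrm{Ric}\ge-C$ there. On $\{r\le2\}$ the Ricci curvature is positive.

Every point is within distance $3$ of the slice $\{r=3\}$, whose diameter is uniformly bounded. By Gromov's precompactness theorem, a subsequence of $Z_N$ converges to a compact space $Z$.

*The limit of the axes.* Let $\iota_N:\mathbb R^3\to Z_N$ parametrize the axis in one half of the double. It satisfies (a) for $W_{I_N}$. It also satisfies (b) uniformly in $N$: for $t\le1$ use the path in Lemma 2, and for $t\ge1$ use the diameter bound.

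For a lower bound, let $0<t\le1$. A curve of length less than $1$ from $\iota_NP$ to $\iota_NT_tP$ stays in $\{r<1\}$. It lifts to a curve from $P$ to $T_tP+2\pi\nu$ for some $\nu\in\mathbb Z^3$. Since $a\ge1$, we must have $\nu_1=\nu_2=0$. Since $|t+2\pi\nu_3|\ge t$, Lemma 2 gives
$$d(\iota_NP,\iota_NT_tP)\ge\min\{1,\ c\psi(t)-\rho_N\}.\tag{10}$$

The functions $W_{I_N}$ are uniformly bounded and converge uniformly to $W_I$, where $I=\{i\le0\}$. By (a) and (b), the images of two points whose coordinates differ by $(\Delta x,\Delta y,\Delta z)$ are at distance at most
$$2|\Delta x|+2|\Delta y|+C(|\Delta z|+|\Delta y|)^\alpha.$$
So the periodic maps $\iota_N$ are equicontinuous. After passing to a subsequence, they converge uniformly to a continuous map $\iota:\mathbb R^3\to Z$.

The flows of $Y$ converge, so $\iota$ satisfies (a) for $W_I$. It satisfies (b), and by (10) it satisfies (c) for all $j\le0$. All such $j$ are active for $I$.

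Apply Corollary 6 with $R=1$ and $j_1=-2$, and let $j_0\to-\infty$. For $q<p$ the sum diverges, so $c_E(Z)=\infty$. A fixed rescaling of the $Z_N$ turns the bound $\mathrm{Ric}\ge-C$ into $\mathrm{Ric}\ge-(n-1)$. ∎

### Proof of Theorem C

Take $m=4$, $k=n-6\ge9$, $\beta=1$, $b=1/2$ and $\sigma=2/p$. Then (2) holds. With coordinates $x,y\in\mathbb R^2$, the form
$$\omega=-x_1dy_1-x_2dy_2$$
satisfies (3). Proposition 1 with $\rho=1$ gives a complete metric on $\mathbb R^n$ with $\mathrm{Ric}>0$.

The integer points of the axis form the Heisenberg group $\Gamma$, with product
$$(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+x\cdot y').$$
Let $\mathcal S$ consist of the elements $(\pm e_i,0,0)$ and $(0,\pm e_i,0)$ for $i=1,2$. Naor and Young [NY, Theorem 1 and its $L^1$-valued form in the introduction] proved that every finitely supported $u:\Gamma\to L^1$ satisfies
$$\Big(\sum_{t=1}^\infty\frac1{t^2}\Big(\sum_{P\in\Gamma}\|u(T_tP)-u(P)\|\Big)^2\Big)^{1/2}\le C\sum_{P\in\Gamma}\sum_{\gamma\in\mathcal S}\|u(P\gamma)-u(P)\|.\tag{11}$$

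For $\gamma\in\mathcal S$, the points $P$ and $P\gamma$ are joined by a horizontal segment, so $d(P,P\gamma)\le2$. Moving first in $y$, then in $x$, and then using Lemma 2 shows that the box $Q=[-R,R]^4\times[-R^2,R^2]$ lies in $B(0,12R)$.

Let $\Phi:B(0,12R)\to L^1$ be $1$-Lipschitz with $D$-Lipschitz inverse and $\Phi(0)=0$. Take a smooth cutoff $\zeta$ supported in $(-1,1)^5$ and equal to $1$ on $[-\frac12,\frac12]^5$. On $\Gamma$ put $u=\zeta(x/R,y/R,z/R^2)\,\Phi$, extended by zero outside $Q$.

If $P$ or $P\gamma$ lies in $Q$, the cutoff changes by at most $C/R$ between them. Hence the right side of (11) is at most $CR^6$.

By Lemma 2 there is a fixed $t_0$ such that, for $t_0\le t\le R^2/4$, the inner sum on the left is at least $cR^6\psi(t)/D$. Therefore, for large $R$,
$$D\ge c\Big(\sum_{t_0\le t\le R^2/4}\frac1{t(1+\log t)^{2/p}}\Big)^{1/2}\ge c(\log R)^{1/2-1/p}.\qquad∎$$
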